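\documentclass[twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Stickelberger matrices and $L$-values modulo $\ell$]
{Stickelberger matrices and the non-vanishing of Dirichlet $L$-values
modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M20, 11R18, 11R29}

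\begin{abstract}
Let $\ell$ be a prime and let $\lambda$ be a fixed Dirichlet character. We
prove that $L(0,\lambda\chi)$ is a unit at a given prime over $\ell$ for at
least $M^{2/3-\varepsilon}$ characters $\chi$ modulo $M$, whenever $M$ is
large, prime to the modulus of $\lambda$, and $\ell\nmid M\varphi(M)$. The
earlier exponent, due to Burungale and Sun, is $1/2$. For prime moduli the
$\varepsilon$ can be removed.

For trivial $\lambda$ and every odd $\ell$ we raise the exponent to
$29/36-\varepsilon$ for infinitely many prime moduli. Given $\varepsilon>0$,
for all but finitely many $\ell$ we reach the exponent $1-\varepsilon$ on a
set of prime moduli of upper density at least $1-\varepsilon$.

It follows from the proof that the cyclotomic units of $\Q(\zeta_p)^+$ have
signature rank $\gg p^{2/3}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:1}

Let $\ell$ be a prime, let $\fl$ be a prime of $\overline{\Q}$ over $\ell$,
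and let $\F=\overline{\F}_\ell$ be its residue field. Let $\lambda$ be a
Dirichlet character modulo $f\geq 1$, not necessarily primitive, and let
$M\geq 3$ be prime to $f\ell$. For a character $\chi$ modulo $M$ put
\[
L(s,\lambda\chi)=\sum_{n\geq 1}\lambda(n)\chi(n)n^{-s}.
\]
If $\chi$ is not principal, then
\begin{equation}
\label{E:L0}
L(0,\lambda\chi)=-\sum_{n \bmod fM}\lambda(n)\chi(n)
\Big\{\frac{n}{fM}\Big\},
\end{equation}
where $\{\cdot\}$ is the fractional part. This algebraic number is
$\fl$-integral (see Lemma \ref{L:transform}). We are concerned with how often
it is nonzero modulo $\fl$, that is, with
\[
N_\fl(\lambda,M):=\#\{\chi \bmod M \text{ nonprincipal}:\
L(0,\lambda\chi)\not\equiv 0 \bmod \fl\}.
\]
When $f=1$ and $M=p$ is prime, this number does not depend on the choice of
$\fl$ over $\ell$, and we write $N_\ell(p)$. Only odd characters contribute to
it, and one expects that almost all of them do.

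When $M$ runs through the powers of one prime, Washington \cite{Wa78} proved
that only finitely many characters of the appropriate parity give a non-unit;
see also \cite{Fr82,Si87}. Much less is known when the prime factors of $M$
grow, and in particular for prime $M$. For $\ell\nmid M\varphi(M)$, Burungale
and Sun \cite{BS20} obtained a lower bound for $N_\fl(\lambda,M)$ with exponent
$1/2$ by a homological method. We know of no better published exponent. Our
first theorem goes past the square root for every large modulus of this kind.

\begin{theorem}
\label{T:1}
Suppose that $(M,f)=1$ and $\ell\nmid M\varphi(M)$.
\begin{enumerate}
\item[(i)] For $\varepsilon>0$ and $M\geq M_0(f,\varepsilon)$ we have
$N_\fl(\lambda,M)\geq M^{2/3-\varepsilon}$.
\item[(ii)] There is $c_f>0$ such that $N_\fl(\lambda,p)\geq c_f\,p^{2/3}$
whenever $M=p\geq p_0(f)$ is prime.
\end{enumerate}
The constants do not depend on $\ell$.
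\end{theorem}

The values at negative integers are treated in Section \ref{S:6}.

\begin{remark}
\label{R:1}
The proof bounds from below the rank modulo $\ell$ of a Stickelberger matrix,
which for $f=1$ is $(-\{ab/M\})_{a,b}$. The rank of this matrix differs by at
most one from that of $(\lfloor ab/M\rfloor)_{a,b}$. We keep only the rows for
which $a/M$ is very close to a fraction of denominator $k\ll M^{1/3}$. On the
columns $b\leq M^{2/3}$, the difference of two suitable such rows is the
characteristic function of an arithmetic progression of difference $k$. About
$M^{2/3}$ of these progressions are linearly independent.
\end{remark}

Next we take $f=1$ and let the prime modulus $p$ vary. The characters counted
by $N_\ell(p)$ form a union of cycles of the permutation
$\chi\mapsto\chi^\ell$. This symmetry underlies \cite{Wa78}, as well as the
results of Estes \cite{Es89} and Stevenhagen \cite{St94} on the parity of class
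numbers. We combine it with a rank estimate for every small subgroup of
$\F_p^\times$.

\begin{theorem}
\label{T:2}
For every odd prime $\ell$ and every $\varepsilon>0$ there are infinitely many
primes $p\not\equiv 1\bmod \ell$ such that
\[
N_\ell(p)\geq p^{29/36-\varepsilon}.
\]
\end{theorem}

If finitely many $\ell$ may be discarded, the exponent comes arbitrarily close
to its largest possible value. The device for discarding them is that of Gupta
and Murty \cite{GM84} in their work on primitive roots.

\begin{theorem}
\label{T:3}
Let $\varepsilon>0$. For all but finitely many primes $\ell$, the primes $p$
such that $\ell\nmid p(p-1)$ and
\[
N_\ell(p)\geq p^{1-\varepsilon}
\]
have upper density at least $1-\varepsilon$ in the set of all primes.
\end{theorem}

\begin{remark}
\label{R:2}
These theorems fall short of the expected statement. We do not prove that a
positive proportion of the $L$-values are units, and the exceptional set of
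$\ell$ in Theorem \ref{T:3} is not effective, although its size is bounded in
terms of $\varepsilon$.
\end{remark}

We record two consequences for cyclotomic fields. The \emph{signature rank} of
a group of units in a totally real field is the dimension over $\F_2$ of the
group of their sign vectors at the real embeddings. For the cyclotomic units of
$\Q(\zeta_p)^+$, Dummit, Dummit and Kisilevsky \cite{DDK19} gave a lower bound
of order $\log p$.

\begin{corollary}
\label{C:1}
There is an absolute constant $c>0$ such that the following hold for all
sufficiently large primes $p$.

(i) If $\ell\nmid p(p-1)$, then the $\chi$-eigenspace of
$\mathrm{Cl}(\Q(\zeta_p))\otimes\F$ vanishes for at least
$N_\ell(p)\geq cp^{2/3}$ odd characters $\chi$.

(ii) The cyclotomic units of $\Q(\zeta_p)^+$ have signature rank at least
$cp^{2/3}$.
\end{corollary}

\begin{proof}
(i) Let $\tau_a(\zeta_p)=\zeta_p^a$. By Stickelberger's theorem
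\cite[Theorem 6.10]{Wa97}, the element $\sum_{a=1}^{p-1}a\tau_a^{-1}$
annihilates the class group. It acts on the $\chi$-eigenspace as
$-pL(0,\overline\chi)$. Now apply Theorem \ref{T:1}.

(ii) Under $\zeta_p\mapsto e^{2\pi ib/p}$ the unit
$(\zeta_p^a-\zeta_p^{-a})/(\zeta_p-\zeta_p^{-1})$ has sign
$(-1)^{\lfloor 2ab/p\rfloor+\lfloor 2b/p\rfloor}$. In $\Z_{(2)}$ we have
$\lfloor 2ab/p\rfloor\equiv-\{2ab/p\}\bmod 2$. Hence the matrix of signs differs
from $(-\{2ab/p\})_{a,b}$ by a matrix of rank at most one. The claim follows
from Proposition \ref{P:prime}, which holds also for $\ell=2$.
\end{proof}

Throughout, $G=(\Z/M\Z)^\times$, and we do not distinguish an $\fl$-integral
number from its image in $\F$. If $\ell\nmid\varphi(M)$, reduction modulo $\fl$
identifies the characters modulo $M$ with $\mathrm{Hom}(G,\F^\times)$. Section
\ref{S:2} contains two general lemmas. Theorem \ref{T:1} is proved at the end
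of Section \ref{S:3}. Section \ref{S:4} studies the non-vanishing characters
through their restrictions to subgroups, and Theorems \ref{T:2} and \ref{T:3}
are deduced from this in Section \ref{S:5}. Section \ref{S:6} deals with other
critical values and with what remains open.

\section{Two lemmas about group matrices and lattices}
\label{S:2}

The first lemma is a form of the factorization of the group determinant. The
second is not needed before Section \ref{S:4}.

\begin{lemma}
\label{L:rank}
Let $G$ be a finite abelian group of order prime to $\ell$, let $H$ be a
subgroup, and let $\theta:G\to\F$. For $\chi\in\mathrm{Hom}(G,\F^\times)$ put
$\widehat\theta(\chi)=\sum_{a\in G}\chi(a)\theta(a)$. Then the rank of
$(\theta(ab))_{a\in G,\,b\in H}$ is the number of distinct restrictions to $H$
of the characters $\chi$ with $\widehat\theta(\chi)\neq0$.
\end{lemma}

\begin{proof}
The character table of $G$ is invertible over $\F$, and
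$\sum_a\chi(a)\theta(ab)=\widehat\theta(\chi)\chi(b)^{-1}$. So the row space is
spanned by the functions $\chi^{-1}|_H$ with $\widehat\theta(\chi)\neq 0$.
Distinct characters of $H$ are linearly independent.
\end{proof}

For a prime $p$ and $h\in\F_p^\times$, let $\Lambda_h$ be the lattice of
$(u,v)\in\Z^2$ with $u\equiv hv\bmod p$. Let $\hgt(h)$ be the least value of
$\max(|u|,|v|)$ on its nonzero vectors. By Minkowski's theorem
$\hgt(h)\leq\sqrt p$. Thus a shortest vector has both coordinates prime to $p$
and determines $h$, so that
\begin{equation}
\label{E:height}
\#\{h\in\F_p^\times:\ \hgt(h)\leq T\}\leq 4T^2.
\end{equation}
For a subgroup $H\subseteq\F_p^\times$, let $E_H(T)$ be the number of pairs of
integers $(u,v)$ prime to $p$ with $|u|,|v|\leq T$ and $u/v\in H$.

\begin{lemma}
\label{L:lattice}
(i) There is an absolute constant $C\geq1$ such that $\Lambda_h$ has at most
$C(T^2/p+T/\hgt(h))$ nonzero points in $[-T,T]^2$.

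(ii) Let $H$ have order $m$ and index $Q$. For $\eta>0$ and $W\geq 1$,
\[
E_H(W)\ll_\eta \frac{W^2}{Q}+Wp^{\eta}\big(m^{1/2}Q^{-1/4}+m^{1/4}\big).
\]
\end{lemma}

\begin{proof}
(i) The successive minima $\mu_1=\hgt(h)\leq\mu_2$ satisfy
$\mu_1\mu_2\asymp p$. There is no nonzero point if $T<\mu_1$, and there are
$O((1+T/\mu_1)(1+T/\mu_2))$ points in any case.

(ii) Put $\Sigma=\sum_{h\in H}1/\hgt(h)$. By (i), for every $T$ we have
\begin{equation}
\label{E:ET}
E_H(T)\ll T^2/Q+T\Sigma ,
\end{equation}
so it suffices to bound $\Sigma$. Splitting the sum at height $\sqrt m$ and
using (\ref{E:height}) gives $\Sigma\ll\sqrt m$.

Now take $T=m^{1/2}Q^{1/4}$, so that $T^2<p$. Multiplying two pairs
coordinatewise, and using the divisor bound and (\ref{E:ET}), we get
\[
E_H(T)^2\ll_\eta p^{2\eta}E_H(T^2)\ll p^{2\eta}\big(T^4/Q+T^2\sqrt m\big).
\]
If $h\in H$ has height at most $T$, the multiples of a shortest vector of
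$\Lambda_h$ contribute at least $T/\hgt(h)$ to $E_H(T)$. Hence
\[
\Sigma\leq\frac{m}{T}+\frac{E_H(T)}{T}
\ll_\eta p^\eta\big(m^{1/2}Q^{-1/4}+m^{1/4}\big).\qedhere
\]
\end{proof}

\section{Ranks of twisted Stickelberger matrices}
\label{S:3}

Until the proof of Theorem \ref{T:1} we assume only that $(M,f\ell)=1$. In
particular $\ell$ may divide $\varphi(M)$. No implied constant in this section
depends on $\ell$.

\subsection{Twisted Stickelberger functions}
\label{S:3.1}

Define $S$ on $\Z$ by $S(0)=0$ and $S(n)-S(n-1)=\lambda(n)$, and let
$\sigma=S(f)$. The function
\begin{equation}
\label{E:theta}
\theta(a):=S\Big(\Big\lfloor\frac{fa}{M}\Big\rfloor\Big)-\frac{\sigma a}{M}
\end{equation}
has period $M$ and is $\fl$-integral. For $f=1$ it is $-\{a/M\}$. If $H$ is a
subgroup of $G$, we write $\rho(H)$ for the rank over $\F$ of the
\emph{Stickelberger matrix}
\[
(\theta(ab))_{a\in G,\,b\in H}.
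\]
Replacing $H$ by one of its cosets only permutes the rows.

\begin{lemma}
\label{L:transform}
For every nonprincipal character $\chi$ modulo $M$,
\[
\sum_{a\in G}\chi(a)\theta(a)
=\overline\chi(f)\,\overline\lambda(-M)\,L(0,\lambda\chi).
\]
\end{lemma}

\begin{proof}
We have
$S(\lfloor ft\rfloor)=\sum_{j=1}^f\lambda(j)(\lfloor t-j/f\rfloor+1)$.
Therefore, up to an additive constant,
\[
\theta(a)=-\sum_{j=1}^f\lambda(j)\Big\{\frac{af-jM}{fM}\Big\}.
\]
The constant does not contribute, because $\chi$ is not principal. As $a$ and
$j$ run modulo $M$ and $f$, the integer $n=af-jM$ runs modulo $fM$. Moreover
$\chi(n)=\chi(a)\chi(f)$ and $\lambda(n)=\lambda(j)\lambda(-M)$. It remains to
apply (\ref{E:L0}).
\end{proof}

\subsection{Arithmetic progressions in the row space}
\label{S:3.2}

Let $X>1$ be a real parameter, and put
\[
B=\frac{M}{fX},\qquad \cB=\{b\in\Z:\ 1\leq b\leq B,\ (b,M)=1\}.
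\]
Let $\cR$ be the space of functions $\cB\to\F$ spanned by $b\mapsto b$ and by
the functions $b\mapsto\theta(ab)$ for $a\in G$. For every coset $gH$ of a
subgroup $H$ we have
\begin{equation}
\label{E:dim}
\dim \cR|_{\cB\cap gH}\leq\rho(H)+1 .
\end{equation}
For positive integers $k,x$ with $(k,fx)=1$, put
\[
P_{k,x}=\{b\in\Z:\ fxb\geq M,\ \ fxb\equiv M\bmod k\}.
\]
This is an arithmetic progression of difference $k$, and its first term lies in
$[\frac{M}{fx},\frac{M}{fx}+k)$. We shall always take $x$ in the interval
\[
I=[\tfrac32X,\,2X),
\]
so that $M/(fx)\leq 2B/3$.

\begin{lemma}
\label{L:key}
Let $x\in I$ and $k\geq1$ be integers with $(k,fxM)=1$ and $(x,M)=1$. Suppose
there is an integer $x_0$ prime to $M$ with $0<x_0<X$ and $x_0\equiv x\bmod k$.
Then the characteristic function of $P_{k,x}\cap\cB$ lies in $\cR$.
\end{lemma}

\begin{proof}
Choose $c\in\Z$ with $cM\equiv-x\bmod k$. The integers
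\[
a=\frac{cM+x}{k},\qquad a_0=\frac{cM+x_0}{k}
\]
are prime to $M$. By (\ref{E:theta}), the function
\[
v(b)=S(\lfloor fab/M\rfloor)-S(\lfloor fa_0b/M\rfloor)
\]
lies in $\cR$. For $b\in\cB$ we have $0<fx_0b/M<1$ and $0<fxb/M<2$, and
\[
\Big\lfloor\frac{fa_0b}{M}\Big\rfloor=\Big\lfloor\frac{fcb}{k}\Big\rfloor,
\qquad
\Big\lfloor\frac{fab}{M}\Big\rfloor
=\Big\lfloor\frac{fcb+\lfloor fxb/M\rfloor}{k}\Big\rfloor .
\]
These two integers differ if and only if $fxb\geq M$ and $k\mid fcb+1$. Since
$M(fcb+1)\equiv M-fxb\bmod k$, this happens exactly when $b\in P_{k,x}$. In that
case they equal $j-1$ and $j$, where $jk=fcb+1$, and so
$v(b)=\lambda(j)=\overline\lambda(k)$. Thus $\lambda(k)v$ is the required
function.
\end{proof}

\subsection{Lower bounds for the rank}
\label{S:3.3}

Here we take $X=(M/f)^{1/3}$, so that $B=X^2$.

\begin{proposition}
\label{P:prime}
If $M=p\geq p_0(f)$ is prime, then $\rho(G)\gg_f p^{2/3}$.
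\end{proposition}

\begin{proof}
Put $K=\lfloor X/2\rfloor$, and let $\mathcal K$ be the set of squarefree
integers $k\leq K$ prime to $f\ell$. Let $k\in\mathcal K$ and
$u\in(\Z/k\Z)^\times$. Since $I$ has length $X/2\geq k$, it contains an integer
$x$ with $fxu\equiv p\bmod k$. Lemma \ref{L:key} applies, with $x_0$ the least
positive residue of $x$. Let $v_{k,u}\in\cR$ be the function it gives, and let
$b_{k,u}$ be the first term of $P_{k,x}$. Then
\[
b_{k,u}\equiv u\bmod k,\qquad b_{k,u}<2B/3+k .
\]

We claim that the $v_{k,u}$ are linearly independent. Suppose that
$\sum c_{k,u}v_{k,u}=0$, and put
\[
A_k(z)=\sum_u c_{k,u}z^{b_{k,u}},\qquad
R(z)=\sum_{k\in\mathcal K}\frac{A_k(z)}{1-z^k}\in\F[[z]] .
\]
The series $R$ has no term of degree at most $B$. On the other hand,
$R(z)\prod_{k\in\mathcal K}(1-z^k)$ is a polynomial of degree less than
\[
\frac{2B}{3}+\frac{K(K+1)}{2}\leq\frac{2B}{3}+\frac{X^2}{4}<B .
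\]
Hence $R=0$. Suppose that some $c_{k,u}$ is nonzero, with $k$ as large as
possible. The terms of $R$ of smaller index have no pole at a primitive $k$-th
root of unity in $\F$. So $A_k$ vanishes at all these roots, and since
$\ell\nmid k$ it is divisible by the cyclotomic polynomial $\Phi_k$. But $k$ is
squarefree, so the $z^u$ with $u\in(\Z/k\Z)^\times$ form a $\Z$-basis of
$\Z[z]/(\Phi_k)$. They therefore form a basis of $\F[z]/(\Phi_k)$, which is a
contradiction.

By (\ref{E:dim}) we obtain $\rho(G)+1\geq\sum_{k\in\mathcal K}\varphi(k)$. For
fixed $d$, the sum of $\varphi(k)$ over squarefree $k\leq K$ prime to $d$ is
asymptotic to a positive multiple of $K^2$. The multiples of $\ell$ contribute
at most $K^2/\ell$ to it. We use $d=f$ when $\ell$ is large in terms of $f$, and
$d=f\ell$ for the finitely many other $\ell$. This gives
$\sum_{k\in\mathcal K}\varphi(k)\gg_f K^2$.
\end{proof}

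For composite $M$ some columns are missing, and we use a cruder principle:
nonzero functions on a finite set of integers are linearly independent if the
least elements of their supports are distinct.

\begin{proposition}
\label{P:general}
If $M\geq M_0(f,\varepsilon)$, then $\rho(G)\geq M^{2/3-\varepsilon}$.
\end{proposition}

\begin{proof}
Among $J$ consecutive terms of a progression whose difference is prime to an
integer $n$, at least $J\varphi(n)/n-2^{\omega(n)}$ are prime to $n$, by
inclusion and exclusion. Here $\omega(n)$ counts the prime factors of $n$. We
can therefore choose an integer $J=M^{o(1)}$ for which there is at least one
such term whenever $n\leq M^2$. Put $K=X/(2J)$, so that $K/2>M^{1/4}$ for large
$M$.

Consider the pairs $(k,x)$ in which $k\in(K/2,K]$ is a prime not dividing $fM$
and $x\in I$ is prime to $kM$. Their number is
\[
\gg\frac{KX}{J\log M}=M^{2/3-o(1)} .
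\]
For each pair there is a positive $x_0\leq Jk<X$ that is prime to $M$ and
congruent to $x$ modulo $k$, so Lemma \ref{L:key} applies. The least element $b$
of $P_{k,x}$ prime to $M$ satisfies
\begin{equation}
\label{E:pivot}
X^3/x\leq b<X^3/x+X/2\leq B .
\end{equation}

A given $b$ arises from at most six pairs. Indeed, the numbers $X^3/x$ for
$x\in I$ are more than $X/4$ apart, so (\ref{E:pivot}) leaves at most two values
of $x$. Given $x$, the prime $k>M^{1/4}$ divides $fxb-M$. This integer lies
strictly between $0$ and $M$, which leaves at most three values of $k$. Thus
$\dim\cR\geq M^{2/3-o(1)}$, and we conclude by (\ref{E:dim}).
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{T:1}]
By Lemma \ref{L:rank} with $H=G$ and Lemma \ref{L:transform}, we have
$N_\fl(\lambda,M)\geq\rho(G)-1$. Apply Propositions \ref{P:general} and
\ref{P:prime}.
\end{proof}

\section{Restrictions to subgroups of $\F_p^\times$}
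\label{S:4}

In this section and the next we take $f=1$ and $M=p\neq\ell$, so that
$\theta(a)=-\{a/p\}$. When $\ell\nmid p-1$, we write $\cN$ for the set of
characters with $\widehat\theta(\chi)\neq0$ in $\F$. By Lemma
\ref{L:transform}, its nonprincipal members are those counted by $N_\ell(p)$.

We first show that the exponent $2/3$ survives when the columns are confined to
a subgroup.

\begin{proposition}
\label{P:subgroup}
Let $H\subseteq\F_p^\times$ be a subgroup of order $m\leq p^{0.59}$. Then for
every $\varepsilon>0$ we have $\rho(H)\gg_\varepsilon m^{2/3}p^{-\varepsilon}$.
\end{proposition}

\begin{proof}
Since $\theta(1)\neq0$ we have $\rho(H)\geq1$. We may thus assume that
$m>p^\varepsilon$ and that $p$ is large. Let $Q$ be the index of $H$, and put
\[
\eta=\min\Big(\frac{\varepsilon}{24},\frac1{480}\Big),\quad X=m^{1/3},\quad
L=\lfloor Qp^{-\eta}\rfloor,\quad W=2XL .
\]
We use the notation of Section \ref{S:3.2} with this $X$, so that $B=p/X$. Note
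that
\begin{equation}
\label{E:LX}
LX\leq p^{1-\eta}/X^2 .
\end{equation}
We have $m^{1/2}Q^{-1/4}\ll Xp^{-1/240}$ and
$m^{1/4}\leq Xp^{-\varepsilon/12}$. So Lemma \ref{L:lattice}(ii) gives
\begin{equation}
\label{E:EW}
E_H(W)\ll_\varepsilon X^2Lp^{-\eta}.
\end{equation}

Consider the triples $(k,x,b)$ in which $k\in(X/2,X)$ is prime, $x\in I$ is not
divisible by $k$, and $b$ is one of the first $L$ terms of $P_{k,x}$. There are
$\gg X^2L/\log p$ of them. Lemma \ref{L:key} applies to each $(k,x)$, and
(\ref{E:LX}) gives
\begin{equation}
\label{E:range}
p/x\leq b<p/x+LX\leq B .
\end{equation}
Call the triple \emph{bad} if an earlier term $b'$ of $P_{k,x}$ lies in the
coset $bH$.

For a bad triple write $xb-p=ky$ and $xb'-p=ky'$. The first term of $P_{k,x}$
has $0<y<x$, and each step along the progression increases $y$ by $x$. Hence
\[
0<y'<y\leq W,\qquad x\mid y-y',\qquad y/y'\equiv b/b'\in H .
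\]
Given $(y,y')$, there are $O_\varepsilon(p^{\eta/2})$ choices for the divisor
$x$. The congruence $ky\equiv-p\bmod x$ shows that $y$ is prime to $x$, and it
determines $k$ because $k<x$. Then $b$ is determined too. By (\ref{E:EW}), the
number of bad triples is $O_\varepsilon(X^2Lp^{-\eta/2})$. So
$\gg X^2L/\log p$ triples are not bad.

The numbers $p/x$ for $x\in I$ are more than $p/(4X^2)$ apart. By (\ref{E:LX})
and (\ref{E:range}), the integer $b$ therefore determines $x$. The prime $k$
divides $xb-p\in(0,p)$, so each $b$ occurs in at most $\log_2p$ triples.
Consequently there are $\gg X^2L/(\log p)^2$ integers $b\in\cB$, each of which
is the least element of $P_{k,x}\cap bH$ for some pair $(k,x)$ as above. Those
lying in one coset $gH$ give linearly independent elements of
$\cR|_{\cB\cap gH}$. Summing (\ref{E:dim}) over the $Q$ cosets, we find
\[
Q(\rho(H)+1)\gg X^2L/(\log p)^2 .
\]
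Since $\rho(H)\geq1$ and $\eta<\varepsilon$, the proposition follows.
\end{proof}

We next produce a member of $\cN$ of large order. The idea of isolating one
discontinuity in a sum of fractional parts goes back to Ferrero and Washington
\cite{FW79,Wa78}.

\begin{proposition}
\label{P:order}
For every $s\geq1$ there is a number $R(s)$ with the following property. If
$\ell\nmid p(p-1)$ and $r_1,\dots,r_s>R(s)$ are distinct prime factors of $p-1$,
then $\cN$ contains a character whose order is divisible by $r_1\cdots r_s$.
\end{proposition}

\begin{proof}
Let $n=2^s$ and $\eta=1/(8Cn)$, with $C$ as in Lemma \ref{L:lattice}(i). Since
$p>R(s)$, we may assume that $p$ is large in terms of $s$. Choose
$h_i\in\F_p^\times$ with $h_i^{r_i}=1$, uniformly and independently, and put
$h_A=\prod_{i\in A}h_i$ for $A\subseteq\{1,\dots,s\}$. For $A\neq A'$ the ratio
$h_A/h_{A'}$ is uniformly distributed in a group of order greater than $R(s)$.
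By (\ref{E:height}), if $R(s)$ is large enough we can fix a choice with
\begin{equation}
\label{E:apart}
\hgt(h_A/h_{A'})>1/\eta\qquad\text{for all }A\neq A'.
\end{equation}
Define $D(a)=\sum_A(-1)^{|A|}\theta(ah_A)$ for $a\in\F_p$. Then $D(0)=0$ and
\[
\widehat D(\chi)=\widehat\theta(\chi)\prod_{i=1}^s\big(1-\chi(h_i)^{-1}\big).
\]
If $\chi(h_i)\neq1$, then $r_i$ divides the order of $\chi$. So it is enough to
show that $D$ is not identically zero in $\F$.

By Dirichlet's box principle there are $d\in\F_p^\times$ and integers
$e_A\equiv dh_A$ with $|e_A|\leq\eta p$ for all $A$. After doubling $d$ several
times and perhaps changing its sign, we may also assume that $e_{A_0}>\eta p/2$
for some $A_0$. Call a residue class modulo $p$ \emph{far} if it does not meet
$[-\eta p,\eta p]$. Then
\begin{equation}
\label{E:jump}
\theta((a+d)h_A)-\theta(ah_A)=
\begin{cases}
-e_A/p & \text{if $ah_A$ is far},\\
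1-e_A/p & \text{if $ah_A\equiv v$ with $-e_A\leq v<0$}.
\end{cases}
\end{equation}

Since $n(2\eta p+1)<p$, there is an $a'$ such that every $a'h_A$ is far. Next
let $v$ run through the $e_{A_0}$ integers in $[-e_{A_0},0)$. For $A\neq A_0$,
Lemma \ref{L:lattice}(i) and (\ref{E:apart}) show that $vh_A/h_{A_0}$ fails to
be far for at most $2C\eta^2p=\eta p/(4n)$ of them. As $e_{A_0}>\eta p/2$, we
can choose $v$ so that, with $a=v/h_{A_0}$, the class $ah_A$ is far for all
$A\neq A_0$. By (\ref{E:jump}),
\[
\big(D(a+d)-D(a)\big)-\big(D(a'+d)-D(a')\big)=\pm1 .
\]
Hence $D\neq0$.
\end{proof}

\section{Frobenius cycles of non-vanishing characters}
\label{S:5}

The function $\theta$ takes its values in $\F_\ell$, so
$\widehat\theta(\chi^\ell)=\widehat\theta(\chi)^\ell$. Therefore
\begin{equation}
\label{E:frob}
\chi\in\cN\ \Longrightarrow\ \chi^\ell\in\cN .
\end{equation}

For Theorem \ref{T:2} we need the prime number theorem for powerful moduli in
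the following form. Fix a finite set of primes and a number $c>12/5$. If $q$
tends to infinity through integers composed of these primes, then
\begin{equation}
\label{E:PNT}
\pi(x;q,a)\sim\frac{x}{\varphi(q)\log x}
\qquad\text{for }x\geq q^{c},\ (a,q)=1 .
\end{equation}
This is the known consequence of the zero-free region of Gallagher \cite{Ga72}
and Iwaniec \cite{Iw74} and of Huxley's density theorem \cite{Hu75}.

\begin{proof}[Proof of Theorem \protect\ref{T:2}]
Fix $c$ with $12/5<c<2.43$. For large $n$ put $q=2^{n+1}\ell$ and $x=2q^c$. By
(\ref{E:PNT}) there are $\gg_\ell x/(2^n\log x)$ primes $p\in(x/2,x]$ with
\[
p\equiv1+2^n\bmod 2^{n+1},\qquad p\equiv2\bmod\ell .
\]
For these, $\ell\nmid p(p-1)$ and $p-1=2^nm$ with $m$ odd. Choose $j$ with
$(\log x)^3<2^j\leq2(\log x)^3$. The number of integers $m\leq x/2^n$ with a
prime factor congruent to $1$ modulo $2^j$ is
$O(x\log x/2^{n+j})$. We can therefore choose $p$ so that $m$ has no such
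factor. The order $t$ of $\ell$ modulo $m$ then satisfies $\ord_2t<j$.

Let $H$ be the subgroup of order $m$. We have $m\asymp_\ell p^{1-1/c}$ and
$1-1/c<0.59$, so Proposition \ref{P:subgroup} applies for large $n$. By Lemma
\ref{L:rank}, the nonprincipal members of $\cN$ have at least $\rho(H)-1$
distinct restrictions to $H$.

Let $\chi$ be one of these members. It is odd, since $L(0,\chi)=0$ for even
nonprincipal $\chi$. Hence $2^n$ divides its order. By (\ref{E:frob}), the
characters $\chi^{\ell^{ti}}$ with $i\geq0$ lie in $\cN$, and they all agree on
$H$. If $i>0$ and $\ell^{ti}\equiv1\bmod2^n$, then
\[
n\leq\ord_2(\ell^{2ti}-1)=\ord_2(\ell^2-1)+\ord_2t+\ord_2i .
\]
So at least $2^{n-j}/\ell^2$ of these characters are distinct. It follows that
\[
N_\ell(p)\geq(\rho(H)-1)\frac{2^{n-j}}{\ell^2}
\geq 2^nm^{2/3}p^{-o(1)}=p^{\frac23+\frac1{3c}-o(1)} .
\]
As $c$ tends to $12/5$, the exponent tends to
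$\frac23+\frac5{36}=\frac{29}{36}$.
\end{proof}

For Theorem \ref{T:3} we need $\ell$ to have large order modulo the large prime
factors of $p-1$. Orders modulo $p-1$ were studied by Kurlberg and Pomerance
\cite{KP05}. We use the following estimate \cite[Lemma 2]{GM84}: for $\kappa$
fixed distinct primes, the number of primes $r$ modulo which they generate a
group of order at most $y$ is $O(y^{1+1/\kappa})$.

\begin{lemma}
\label{L:orders}
Let $0<\delta<1/10$ and $\kappa=\lceil2\delta^{-3}\rceil$. Let $\cL$ be a finite
set of primes, and let $x$ be large in terms of $\delta$ and $\cL$. Then all but
$O(\sqrt\delta\,\pi(x))$ primes $p\leq x$, with an absolute implied constant,
have the following property. With at most $\kappa\delta^{-3}$ exceptions, every
$\ell\in\cL$ has order at least $x^{1-2\sqrt\delta}$ modulo the product of the
primes $r>x^\delta$ dividing $p-1$.
\end{lemma}

\begin{proof}
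Put $z=x^\delta$ and $w=x^{\delta^3}$. The letters $q,r,r',t$ denote primes,
with $r,r'>z$ and $t>w$. Write $n_y$ for the largest divisor of $n$ with no prime
factor above $y$. For $2\leq y\leq Y^{1/4}$ we have
\begin{equation}
\label{E:smooth}
\sum_{p\leq Y}\log\,(p-1)_y=\sum_{q\leq y}\sum_{i\geq1}\pi(Y;q^i,1)\log q
\ll\frac{Y\log y}{\log Y}.
\end{equation}
Here we used the Brun--Titchmarsh inequality for $q^i\leq\sqrt Y$ and the bound
$Y/q^i$ otherwise. We discard three sets of primes $p\leq x$.

(a) We discard $p$ if $p-1$ has a prime factor $r>x^{1-\delta}$. Write
$p=mr+1$. By the upper bound sieve \cite[Theorem 3.12]{HR74}, the number of such
$p$ is
\[
\ll\sum_{m\leq x^\delta}\frac{x}{\varphi(m)(\log x)^2}\ll\delta\,\pi(x).
\]

(b) We discard $p$ if $U(p)>\sqrt\delta\log x$, where
\[
U(p)=\log\,(p-1)_z+\sum_{r\mid p-1,\ r\leq x^{1-\delta}}\log\,(r-1)_w .
\]
By (\ref{E:smooth}), each dyadic range of $r>z$ contributes $O(\delta^2)$ to
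$\sum r^{-1}\log\,(r-1)_w$. Using (\ref{E:smooth}) and the Brun--Titchmarsh
inequality once more, we get
\[
\sum_{p\leq x}U(p)\ll\delta x+\frac{x}{\delta\log x}\,\delta^2\log x
\ll\delta x .
\]
So $O(\sqrt\delta\,\pi(x))$ primes are discarded.

(c) We discard $p$ if one of the following holds:
\begin{itemize}
\item $p\leq x^{1-\delta}$, or $r^2\mid p-1$ for some $r$;
\item $t^2\mid r-1$ for some $t$ and some $r\mid p-1$;
\item some $t$ divides both $r-1$ and $r'-1$, where $r\neq r'$ divide $p-1$;
\item for some $r\mid p-1$ and $t\mid r-1$, at least $\kappa$ members of $\cL$
are $t$-th powers modulo $r$.
\end{itemize}
Counting integers instead of primes, we see that the first three conditions
remove $O(x/z+x(\log x)^2/w)$ values of $p$. In the fourth, $\kappa$ members of
$\cL$ generate a group of order at most $r/w\leq r^{1-\delta^3}$. By the estimate
quoted above, there are $O_{\delta,\cL}(y^{1-\delta^3/2})$ such $r\leq y$. The
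sum of $x/r$ over those exceeding $z$ is $O_{\delta,\cL}(xz^{-\delta^3/2})$.
Hence (c) removes $o(\pi(x))$ primes.

Let $p$ be a remaining prime, and consider all pairs $(r,t)$ with $r\mid p-1$ and
$t\mid r-1$. By (c), their second entries are distinct. By (a), (b) and (c),
\[
\prod_{(r,t)}t=\prod_{r\mid p-1}\frac{r-1}{(r-1)_w}
\geq2^{-1/\delta}(p-1)e^{-U(p)}\geq x^{1-2\sqrt\delta}.
\]
This product is at most $x$, so there are at most $\delta^{-3}$ pairs. Thus all
but $\kappa\delta^{-3}$ members $\ell$ of $\cL$ are not $t$-th powers modulo $r$
for any pair. For such $\ell$, each $t$ divides the order of $\ell$ modulo the
corresponding $r$.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{T:3}]
Choose $\delta$ so small that $2\sqrt\delta\leq\varepsilon$ and that Lemma
\ref{L:orders} discards at most $\varepsilon\pi(x)/3$ primes. Let $\cL$ be a
finite set of primes $\ell>1+3/\varepsilon$ for which the conclusion of the
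theorem fails. We shall bound $|\cL|$ in terms of $\varepsilon$.

Call a pair $(\ell,p)$ with $\ell\in\cL$ and $p\leq x$ a \emph{failure} if
$\ell\mid p(p-1)$ or $N_\ell(p)<p^{1-\varepsilon}$. For large $x$ there are at
least $\varepsilon|\cL|\pi(x)$ failures.

Suppose that $p$ is not discarded, that $\ell\nmid p(p-1)$, and that $\ell$ is
not one of the exceptions for $p$ in Lemma \ref{L:orders}. The integer $p-1$ has
at most $1/\delta$ prime factors above $x^\delta$. For large $x$, Proposition
\ref{P:order} gives a character $\chi\in\cN$ whose order is divisible by all of
them. Its cycle under $\chi\mapsto\chi^\ell$ has length at least
$x^{1-2\sqrt\delta}\geq p^{1-\varepsilon}$, and it lies in $\cN$ by
(\ref{E:frob}). So $(\ell,p)$ is not a failure.

The primes $p\equiv1\bmod\ell$ have density $1/(\ell-1)<\varepsilon/3$. Counting
the failures and dividing by $\pi(x)$, we obtain
\[
\varepsilon|\cL|\leq\frac{\varepsilon}{3}|\cL|+\frac{\varepsilon}{3}|\cL|
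+\kappa\delta^{-3}.
\]
Hence $|\cL|\leq3\kappa\delta^{-3}/\varepsilon$.
\end{proof}

\section{Other critical values and further questions}
\label{S:6}

\subsection{Negative integers}

Theorem \ref{T:1} allows $\ell$ to divide $f$. The Kummer congruences then carry
it over to the values $L(-n,\lambda\chi)$, which are also considered in
\cite{BS20}.

\begin{theorem}
\label{T:4}
Let $n\geq1$, let $\varepsilon>0$, and let $\ell\nmid 2f$. Suppose that
$(M,f)=1$, that $\ell\nmid M\varphi(M)$, and that $M$ is large in terms of $f$,
$\ell$ and $\varepsilon$. Then $L(-n,\lambda\chi)$ is an $\fl$-adic unit for at
least $M^{2/3-\varepsilon}$ characters $\chi$ modulo $M$. If $M$ is prime, their
number is $\gg_{f,\ell}M^{2/3}$.
\end{theorem}

\begin{proof}
Let $\omega$ be the Teichm\"uller character at $\fl$, and regard
$\lambda\omega^n$ as a character modulo $f\ell$. Let $\chi$ be nonprincipal with
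$\lambda\chi(-1)=(-1)^{n+1}$, and let $\psi$ be the primitive character inducing
$\lambda\chi\omega^{n+1}$. Then $\psi\neq1$, and its conductor is not divisible
by $\ell^2$. By \cite[Corollary 5.13]{Wa97}, the values of the $\ell$-adic
$L$-function of $\psi$ at $0$ and $-n$ are integral and congruent modulo $\ell$.
Multiply them by the respective Euler factors at the primes dividing $fM$, which
are congruent because $\omega(q)\equiv q$. The interpolation formula
\cite[Theorem 5.11]{Wa97} then gives
\[
L(-n,\lambda\chi)\equiv L(0,\lambda\omega^n\chi)\bmod\fl .
\]
For nonprincipal $\chi$ of the other parity, the right side is zero. Now apply
Theorem \ref{T:1} to $\lambda\omega^n$.
\end{proof}

\subsection{Open questions}

Proposition \ref{P:order} and (\ref{E:frob}) reduce the exponent $1-\varepsilon$
to a lower bound for the order of $\ell$ modulo the large prime factors of
$p-1$. This is the only source of the exceptional primes $\ell$ in Theorem
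\ref{T:3}. Theorem \ref{T:1} makes no use of such orders, and it would be
interesting to improve it in the same generality.

\begin{question}
Is the rank of $(\{ab/p\})_{a,b\in\F_p^\times}$ modulo $\ell$ at least $cp$, with
$c>0$ independent of $p$ and of $\ell\neq p$?
\end{question}

A positive answer would give a positive proportion of unit $L$-values whenever
$\ell\nmid p-1$. When $\ell\mid\varphi(M)$, the rank bounds of Section \ref{S:3}
still hold. But $\F[G]$ is then not semisimple and Lemma \ref{L:rank} fails, so
they give no lower bound for $N_\fl(\lambda,M)$.

\end{document}
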